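# Wild analytic Langlands correspondence on the sphere: Hecke operators, Stokes data and confluence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analytic Langlands correspondence for $PGL_2$ on the Riemann sphere with marked points of any multiplicity, carrying non-degenerate principal series of Takiff groups. The Hecke operators are compact, their joint spectrum is simple, and up to sign it is the set of irregular opers with real monodromy and real Stokes data. To prove this, we show that the whole spectral decomposition of the Fuchsian problem survives the confluence of simple poles.

## Introduction

In this paper we determine the spectrum of the Hecke operators for $PGL_2$-bundles on the Riemann sphere with wild ramification.

Following a proposal of Teschner [Te], Etingof, Frenkel and Kazhdan [EFK1, EFK2] conjectured that the Hecke operators on square-integrable half-densities on the moduli space of bundles are compact, and that their spectrum is labelled by the opers with real monodromy. For $PGL_2$ on the sphere with parabolic points, they proved compactness in general and identified the spectrum for four and five points [EFK3, EFK4]. Ambrosino and Teschner [AT] identified it for any number of points carrying spherical principal series. Recently Polishchuk [Po] proved compactness for $PGL_2$ in every genus. In all these results the ramification is tame.

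Wild ramification was considered in [EFK4, §2.14] and studied by Klyuev and Wang [KW]. Assuming that three of the marked points remain simple, they proved that the Hecke operators are compact, that they are strong limits of tame ones, and that their eigenvalues satisfy an oper equation with irregular singularities. They left open whether the spectrum is simple, which condition on the Stokes data describes it, and whether their assumption can be relaxed. We settle these three questions.

Let us describe the setting. Let $P$ be a monic polynomial of degree $d=N+3\ge4$, let $D$ be its divisor of zeros, and put $A=\mathbb C[z]/(P)$. We write $\mathcal P_k$ for the polynomials of degree at most $k$ and identify $A$ with $\mathcal P_{d-1}$. For $a\in A$, let $\mathrm{Nm}(a)$ be its norm and $\langle a\rangle$ the sum of the residues of $a\,dz/P$ on $D$. Put $\mathbf e(w)=e^{w-\bar w}$. The unitary characters of $A^\times$ are given by
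$$\chi(e^a)=\mathbf e(\langle\Lambda a\rangle),\qquad \Lambda\in\mathcal P_{d-1},\qquad \lambda_t:=\operatorname{res}_{t}\frac{\Lambda\,dz}{P}\in\tfrac12\mathbb Z+i\mathbb R\quad(t\in D).$$
We call $(P,\Lambda)$ *admissible* if $\Lambda\neq0$ and $\Lambda$ does not vanish at any multiple root of $P$.

The Takiff group $PGL_2(A)$ acts on the right on functions on $A$ by
$$\pi(g)\psi(y)=|\mathrm{Nm}\,g'(y)|\,\chi(g'(y))\,\psi(gy),$$
where $g'$ is the derivative of the Möbius map $g$. A generic bundle is $\mathcal O\oplus\mathcal O$ or $\mathcal O\oplus\mathcal O(1)$, and a generic line in its restriction to $D$ has a slope $y\in A$. Hence the space of twisted half-densities is $\mathcal H=\mathcal H^0\oplus\mathcal H^1$, where:

- $\mathcal H^0$ consists of the functions $\psi$ on $A$ fixed by $G=PGL_2(\mathbb C)$ for which $\|\psi\|^2=\int_{G\backslash A}|\psi|^2$ is finite;
- $\mathcal H^1$ consists of the functions $\phi$ on $A/\mathcal P_1$ with $\phi(\mu y)=|\mu|^{2-d}\chi(\mu)^{-1}\phi(y)$, $\mu\in\mathbb C^\times$, for which $\|\phi\|^2=\int_{\mathbb P(A/\mathcal P_1)}|\phi|^2$ is finite.

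Put $\omega(x)=\chi(z-x)$. As in [EFK4, KW], Hecke modification at $x\notin D$ gives the integral
$$K_x\phi(y)=|P(x)|\,\omega(x)\int_{\mathbb C}\phi\Big(\frac{z-x}{r-y}\Big)\frac{\chi(r-y)^{-2}}{|\mathrm{Nm}(r-y)|^{2}}\,d^2r .\tag{0.1}$$
The Hecke operator is $H_x=K_x+K_x^*$.

On the spectral side, let $R$ be the remainder of $\Lambda^2-P'^2/4$ modulo $P$. The opers with the formal types prescribed by $\Lambda$ are
$$\partial_x^2\beta=\Big(\frac{R}{P^2}+\frac hP\Big)\beta,\qquad h\in\mathcal P_{N-1}.\tag{0.2}$$
A root of multiplicity $m$ is a singularity of Poincaré rank $m-1$.

We call $h$ *real* if (0.2) has a non-zero real-valued solution $\beta$ on $\mathbb C\setminus D$ that tends to $0$ at every point of $D$. We denote the set of real $h$ by $\mathcal R$. Proposition 1.3 shows that this condition means that the monodromy and the Stokes data are real. By Lemma 1.2, the normalisation
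$$c(\beta):=|\partial\beta|^2-\beta\,\partial\bar\partial\beta=\pi^2$$
determines the solution up to sign, and we call it $\beta_h$. Our main result is the following.

**Theorem 0.1.** *Let $(P,\Lambda)$ be admissible. The integral (0.1), defined for continuous $\phi$, extends to a compact operator $\mathcal H^1\to\mathcal H^0$ which is norm-continuous in $x$. There are orthonormal bases $\{\psi_h\}$ of $\mathcal H^0$ and $\{\phi_h\}$ of $\mathcal H^1$, indexed by $h\in\mathcal R$, such that*
$$K_x\phi_h=\beta_h(x)\,\psi_h .$$
*In particular the $H_x$ commute, and their joint spectrum is simple and consists of the functions $\pm\beta_h$, $h\in\mathcal R$.*

The eigenvectors are explicit in separated variables. Let $\Delta(u)$ be the Vandermonde determinant and $\mathcal K$ the space of symmetric functions in $L^2(\mathbb C^N,|\Delta(u)|^2d^{2N}u)$. Let $\Psi_h\in\mathcal K$ be the product $\prod_{i=1}^N\beta_h(u_i)/|P(u_i)|$ divided by its norm.

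**Theorem 0.2.** *For admissible $(P,\Lambda)$, the set $\mathcal R$ is infinite, closed and discrete, and $\{\Psi_h\}_{h\in\mathcal R}$ is an orthonormal basis of $\mathcal K$.*

The next theorem says that no eigenvalue is created or lost when poles collide.

**Theorem 0.3.** *Let admissible pairs $(P_n,\Lambda_n)$ converge to an admissible pair $(P,\Lambda)$, and let $\mathcal R_n$ be their sets of real opers. Take a ball in $\mathcal P_{N-1}$ whose boundary does not meet $\mathcal R$. For large $n$ there is a bijection $h\mapsto h_n$ between the points of $\mathcal R$ and of $\mathcal R_n$ in this ball, with $h_n\to h$. Up to signs, $\beta_{h_n}\to\beta_h$ locally uniformly off $D$ and $\Psi_{h_n}\to\Psi_h$ in $\mathcal K$.*

**Remark 0.4.** The bounds on $K_x$ in [EFK3, KW] use three distinct marked points and blow up when these collide. We estimate the eigenvalues instead. Two elementary inequalities for the equation $c(\beta)=\pi^2$, proved in Section 1.3, are uniform under confluence.

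Several of our tools come from earlier work.

- The unfolding of a higher order pole into simple poles with diverging residues is used for Takiff co-adjoint orbits in [GMR] and for Hecke operators in [KW].
- The separation of variables is Sklyanin's [Sk]; see [Fr] for its relation to the Langlands correspondence. Its unitarity and the symmetry in Lemma 3.4 were used in the tame case in [AT].
- The description of real opers by Hermitian forms goes back to [Fa].
- The determinant argument in Lemma 1.4 is standard in multiparameter spectral theory [At].

The plan of the paper is the following. In Section 1 we study real opers and prove the uniform estimates. In Section 2 we collect the properties of the Hecke integrals that hold for every divisor. In Section 3 we treat simple poles. In Section 4 we carry out the confluence and prove the three theorems. Section 5 contains examples.

Ramified formal types do not arise from principal series, and we do not treat them. It would be interesting to extend the confluence argument to them, to higher genus and to other groups.

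## 1. Real opers

### 1.1. Local behaviour and Stokes data

Put
$$b=\beta/|P|,\qquad Q_0=R+\tfrac14P'^2-\tfrac12PP'',\qquad L=\partial P\partial-Q_0/P.$$
Then (0.2) is equivalent to $Lb=hb$, that is, to
$$(P\partial)^2b=Qb,\qquad Q=Q_0+Ph\equiv\Lambda^2 \pmod P.\tag{1.1}$$
A real-valued solution also satisfies the conjugate equation. So locally $b=\sum M_{ij}b_i\bar b_j$, where $b_1,b_2$ is a basis of holomorphic solutions and $M$ is Hermitian. It follows that
$$c(\beta)=|P|^2\big(|\partial b|^2-b\,\partial\bar\partial b\big)=-\det M\,\big|P(b_1b_2'-b_2b_1')\big|^2\tag{1.2}$$
is a constant. Equation (0.2) is regular at infinity, so there $b$ equals $|x|^{2-d}$ times a smooth function of $1/x$.

In the rest of this section, $\beta$ is a solution as in the definition of a real oper.

**Lemma 1.1.** *Let $t\in D$. If $\Lambda(t)\ne0$, a punctured neighbourhood of $t$ is covered by finitely many sectors (one slit disc if $t$ is simple), on each of which*
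$$b=a\omega+\bar a\bar\omega+o(1),\qquad P\partial b=O(1),\qquad c(\beta)=4|a\Lambda(t)|^2$$
*for a constant $a$. If $\Lambda(t)=0$, then $b$ and $P\partial b$ are $O(\log^2|x-t|)$.*

*Proof.* If $\Lambda(t)=0$, then $t$ is a regular singularity with both exponents zero, and the claim follows.

Let $\Lambda(t)\neq0$ and let $\zeta$ be a primitive of $\Lambda/P$. Since $\partial\log\omega=\Lambda/P$, we may take $e^{\zeta-\bar\zeta}=\omega$. On suitable sectors, (1.1) has solutions with
$$b_\pm=e^{\pm\zeta}(1+o(1)),\qquad Pb_\pm'=e^{\pm\zeta}(\pm\Lambda(t)+o(1)).$$
For simple $t$ these are the Frobenius solutions. For a root of multiplicity $m>1$, the formal solutions are $e^{\pm\zeta}$ times power series. They are the asymptotic expansions of actual solutions in any open sector of opening $\pi/(m-1)$ [Wa, §12]. We choose sectors containing rays on which $\operatorname{Re}\zeta\to+\infty$ and rays on which $\operatorname{Re}\zeta\to-\infty$, at the rate $|x-t|^{1-m}$.

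Write $b=\alpha_+|b_+|^2+\alpha_-|b_-|^2+2\operatorname{Re}(a\,b_+\bar b_-)$. There are three cases.

- If $t$ is multiple, the condition $\beta\to0$ forces $\alpha_\pm=0$.
- If $t$ is simple and $\operatorname{Re}\lambda_t\neq0$, say $\operatorname{Re}\lambda_t\ge\frac12$, it forces $\alpha_-=0$, and $b_+\to0$.
- If $t$ is simple and $\operatorname{Re}\lambda_t=0$, the monodromy multiplies $|b_\pm|^2$ by numbers different from $1$, so $\alpha_\pm=0$.

In each case the claim follows, using (1.2). ∎

**Lemma 1.2.** *We have $c(\beta)>0$, and $\beta$ is determined by $h$ up to a scalar.*

*Proof.* If $c(\beta)\le0$, then locally $\pm b$ is a sum of squared moduli of holomorphic functions. If there are two independent solutions, some non-zero complex combination $b$ of them has $\det M=0$, and then $|b|$ is locally the modulus of a holomorphic function.

In both cases $\log|b|+\varepsilon\log|P|$ is subharmonic on $\mathbb C\setminus D$. For small $\varepsilon>0$ it tends to $-\infty$ at infinity and, by Lemma 1.1, at $D$. This contradicts the maximum principle. ∎

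We call a holomorphic solution of (0.2) *subdominant* at a multiple root if it decays exponentially along some ray. At a simple root with $\operatorname{Re}\lambda_t\ne0$, the subdominant solution is the Frobenius solution whose exponent has the larger real part. The Stokes matrices are the transition matrices between consecutive bases of subdominant solutions.

**Proposition 1.3.** *The polynomial $h$ is real if and only if the solution space of (0.2) has a monodromy-invariant real structure for which every subdominant solution is a multiple of a real one.*

*Proof.* By Lemma 1.2, $\beta=\operatorname{Im}(e_1\bar e_2)$ for a basis $e_1,e_2$ of solutions. A function of this form is single-valued exactly when the monodromy, which has determinant one, preserves $\mathbb Re_1+\mathbb Re_2$.

By the proof of Lemma 1.1, it then tends to zero on $D$ exactly when the coefficient of the squared modulus of each dominant solution vanishes. If $\nu_1,\nu_2$ are the coefficients of the dominant solution in $e_1,e_2$, this coefficient is $\operatorname{Im}(\nu_1\bar\nu_2)$. The subdominant solution is $\nu_2e_1-\nu_1e_2$, and the claim follows. ∎

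### 1.2. Orthogonality

By Lemma 1.1, $b$ lies in $L^2(\mathbb C,(1+|x|)^{2N-2}d^2x)$, so $\Psi_h$ is well defined.

**Lemma 1.4.** *The vectors $\Psi_h$, $h\in\mathcal R$, are orthonormal.*

*Proof.* Let $b,\tilde b$ correspond to $h\ne\tilde h$. Then
$$\partial\big[P(\tilde b\,\partial b-b\,\partial\tilde b)\big]=(h-\tilde h)\,b\tilde b .$$
Multiply by $\bar x^k$ with $0\le k<N$ and integrate. The boundary terms vanish at $D$ by Lemma 1.1. They vanish at infinity because $\tilde b\,\partial b-b\,\partial\tilde b=O(|x|^{2-2d})$.

So the coefficients of $h-\tilde h$ form a null vector of the matrix $\big(\int x^j\bar x^k\,b\tilde b\big)_{0\le j,k<N}$. The determinant of this matrix is $\frac1{N!}\int|\Delta(u)|^2\prod_i b(u_i)\tilde b(u_i)$, which therefore vanishes. ∎

Let $\Omega\subset\mathbb C^N$ be the set of tuples of distinct points outside $D$. Let $\mathcal T\subset\mathcal K$ be the dense subspace of symmetric functions in $C_c^\infty(\Omega)$. The Gaudin Hamiltonians in separated variables are the coefficients of
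$$\mathcal G(x)=\sum_{j=0}^{N-1}x^j\mathcal G_j=\sum_{i=1}^N\Big(\prod_{l\ne i}\frac{x-u_l}{u_i-u_l}\Big)L_{u_i}.$$
By Lagrange interpolation, $\mathcal G(x)\Psi_h=h(x)\Psi_h$. Integration by parts and Bessel's inequality give, for $\Phi\in\mathcal T$,
$$\sum_{h\in\mathcal R}|h|^2\,|(\Phi,\Psi_h)|^2\le\sum_j\|\mathcal G_j^*\Phi\|^2 .\tag{1.3}$$
Here $|h|$ is the Euclidean norm of the coefficients. The right-hand side is continuous in $(P,\Lambda)$.

### 1.3. Uniform estimates

**Lemma 1.5.** *Let $B$ be a closed disc whose boundary does not meet $D$, and suppose $|Q|\ge\delta>0$ on $B$. Then*
$$\sup_{B\setminus D} b^2\le\max\Big(\sup_{\partial B}b^2,\ \frac{c(\beta)}\delta\Big).$$

*Proof.* At $t\in B\cap D$ we have $|\Lambda(t)|^2=|Q(t)|\ge\delta$. So $\limsup_{x\to t}b^2\le c(\beta)/\delta$ by Lemma 1.1.

At an interior positive maximum of $b^2$ we have $\partial b=0$. The real Hessian of $b$ is semidefinite there, so $|\partial^2b|\le|\partial\bar\partial b|$. By (1.1) and (1.2),
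$$|Q|\,b^2=|P|^2|b\,\partial^2b|\le|P|^2|b\,\partial\bar\partial b|=c(\beta).\qquad ∎$$

This bound does not depend on the positions of the poles inside $B$.

**Proposition 1.6.** *Let $(P_n,\Lambda_n)\to(P,\Lambda)$, all admissible, and let $h_n\in\mathcal R_n$.*

1. *If $h_n\to h$, then $h\in\mathcal R$. Up to signs, $\beta_{h_n}\to\beta_h$ locally uniformly off $D$ and $\Psi_{h_n}\to\Psi_h$ in $\mathcal K$.*
2. *If $|h_n|\to\infty$, then $\sup_x|\beta_{h_n}(x)|/(1+|x|^2)\to0$.*

*Proof.* It suffices to prove each claim along a subsequence of an arbitrary subsequence.

(1) Rescale $\beta_{h_n}$ to a function $\beta_n$ for which the vector $(\beta_n,\partial\beta_n,\partial\bar\partial\beta_n)$ has norm one at a fixed point outside $D$. Pass to a subsequence along which these vectors converge. By continuous dependence of solutions, $\beta_n$ converges locally uniformly off $D$ to a non-zero single-valued real solution $\beta$ of (0.2). Moreover $\beta_n/|x|^2$ converges uniformly near infinity, and $c(\beta_n)\to c(\beta)$.

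Let $t\in D$. If $\Lambda(t)\neq0$, then $|Q_n|\ge\delta>0$ on a fixed disc around $t$ for large $n$. By Lemma 1.5, the $b_n$ are uniformly bounded on this disc.

If $\Lambda(t)=0$, there is exactly one root $t_n$ of $P_n$ near $t$. Given $\varepsilon>0$, we have $|Q_n|\le\varepsilon^2$ on a small disc around $t$ for large $n$. By Gronwall's inequality, holomorphic solutions of (1.1) grow at most like $\exp\big(\varepsilon\int|dx/P_n|\big)$ along paths in this disc. For small $\varepsilon$ this gives $|b_n|\le C|x-t_n|^{-1/2}$.

These bounds show that $\beta\to0$ on $D$. Hence $h\in\mathcal R$ and $c(\beta)>0$. They also show that $b_n^2(1+|x|)^{2N-2}$ is uniformly integrable, so $b_n\to b$ in the weighted $L^2$ space. Both convergence statements follow.

(2) Now rescale so that $\sup|\beta_n|/(1+|x|^2)=1$. We must show that $c_n=c(\beta_n)\to\infty$. Suppose that $c_n$ is bounded along a subsequence. We use the identity
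$$\partial\bar\partial(\beta_n^2)=4|\partial\beta_n|^2-2c_n.\tag{1.4}$$
Integrating it against cut-off functions shows that $\beta_n$ is bounded in $H^1_{loc}(\mathbb C\setminus D)$. So we may assume that $\beta_n\to\beta$ in $L^2_{loc}$ and $h_n/|h_n|\to h_\infty\ne0$. Dividing (0.2) by $|h_n|$ gives $h_\infty\beta/P=0$ in the limit. As the $\beta_n$ are locally uniformly bounded, $\beta_n\to0$ in $L^2_{loc}(\mathbb C)$.

By (1.4), the function $\beta_n^2+2c_n|x-x_0|^2$ is subharmonic off the poles. It is continuous, so it is subharmonic on $\mathbb C$. Thus for every $\rho>0$,
$$\beta_n(x_0)^2\le\frac1{\pi\rho^2}\int_{|x-x_0|<\rho}\beta_n^2+c_n\rho^2.$$
Hence $\beta_n\to0$ uniformly on $|x|\le1$. The same argument applies to $|x|^2\beta_n(1/x)$, which has the same constant $c_n$. This contradicts the normalisation. ∎

Apply (1) to a constant sequence of pairs. Together with Lemma 1.4, it shows that $\mathcal R$ is closed and discrete.

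## 2. Takiff groups and Hecke integrals

### 2.1. Measures and adjoints

Vector spaces carry Lebesgue measure in monomial coordinates. If $F(\mu y)=|\mu|^{-2n}F(y)$ on $\mathbb C^n$, then $\int_{\mathbb P^{n-1}}F$ is the integral over the hyperplane where one coordinate equals $1$. We write a generic element of $G$ as $y\mapsto\nu+\mu/(r-y)$ and use the Haar measure $|\mu|^{-4}d^2\mu\,d^2\nu\,d^2r$. For $F\ge0$ on $A/\mathbb C$, homogeneous of degree $2-2d$, we have
$$\int_{\mathbb P(A/\mathbb C)}F=\int_{G\backslash A}\int_{\mathbb C}F\Big(\frac1{r-y}\Big)\frac{d^2r}{|\mathrm{Nm}(r-y)|^4}.\tag{2.1}$$
Indeed, if we write $F(y)=\int F_0(\mu y+\nu)|\mu|^{2d-4}d^2\mu\,d^2\nu$, both sides equal $\int_AF_0$. The formula also holds for $d=3$.

Put $\sigma_x=(P(z)-P(x))/(z-x)$. For every $x$, multiplication by $z-x$ maps $A/\mathbb C$ onto $A/\mathcal P_1$ with kernel $\mathbb C\sigma_x$. It preserves the measure on the span of $z,\dots,z^{d-2}$. We use the matrices
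$$\iota_r=\begin{pmatrix}0&1\\-1&r\end{pmatrix},\qquad k_{x,r}=\begin{pmatrix}0&z-x\\-1&r\end{pmatrix},\qquad l_{x,s}=\begin{pmatrix}1&-s\\0&z-x\end{pmatrix}.$$
With $\theta(y)=|P(x)|\,\omega(x)\,\phi((z-x)y)$, we have
$$K_x\phi=\int\pi(k_{x,r})\phi\,d^2r=\int\pi(\iota_r)\theta\,d^2r.$$
This function is $G$-invariant, because $\iota_{gr}\,g\,\iota_r^{-1}$ is an affine map of slope $1/g'(r)$ for $g\in G$. Whenever the integrals converge absolutely, (2.1) gives
$$(K_x\phi,\psi)=\int_{\mathbb P(A/\mathbb C)}\theta\bar\psi .\tag{2.2}$$
So the adjoint is the Hecke integral $K_x^*\psi=\int\pi(l_{x,s})\psi\,d^2s$, that is,
$$(K_x^*\psi)\big((z-x)y\big)=|P(x)|\,\bar\omega(x)\int_{\mathbb C}\psi(y+s\sigma_x)\,d^2s.\tag{2.3}$$

### 2.2. Convergence

Let $A^\circ$ be the set of $y$ that generate the algebra $A$ and do not lie in the orbit $Gz$. It has full measure.

**Lemma 2.1.** *The set $A^\circ$ is open. For compact $\mathcal C\subset A^\circ$ we have $\int_{\mathcal C}|\psi|^2\le C\|\psi\|^2$ on $\mathcal H^0$, uniformly under small changes of $P$.*

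*Proof.* It suffices to show that, for a compact set $\mathcal C$ of generators, the $g\in G$ with $g\,\mathcal C\cap\mathcal C\neq\emptyset$ lie in one compact set for all nearby $P$. Otherwise, a limit of normalised matrices has rank one. This gives a relation $\ell(y)\tilde\ell(\tilde y)=0$ with $y,\tilde y\in\mathcal C$ and non-zero $\ell,\tilde\ell\in\mathcal P_1$. Multiplication by either factor has a kernel of dimension at most one in $A$, so this is impossible. ∎

Continuity and smoothness of $\phi\in\mathcal H^1$ refer to its restriction to the unit sphere of $A/\mathcal P_1$.

**Lemma 2.2.** *Let $|\phi|\le1$ on the unit sphere and let $y_0\in A^\circ$. If $x_0\notin D$, the integrand of (0.1) is $O((1+|r|)^{-4})$, uniformly for $(x,y)$ near $(x_0,y_0)$ and under small changes of $P$. If $x_0=t\in D$, the same holds for $r$ outside any neighbourhood of $y_0(t)$.*

*Proof.* The element $\gamma_y(r)=\mathrm{Nm}(r-y)/(r-y)$ is polynomial in $r$. Modulo constants it has degree $d-2$ and leading coefficient $y$. The modulus of the integrand is
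$$|\mathrm{Nm}(r-y)|^{d-4}\,\big|\phi\big((z-x)\gamma_y(r)\big)\big|,$$
and $d(d-4)-(d-2)^2=-4$. So it suffices to check that neither $y$ nor $\gamma_y(r)$ lies in $\mathbb C+\mathbb C\sigma_x$.

The non-constant elements of this plane lie in $Gz$ if $x\notin D$, and are not generators if $x\in D$. On the other hand, $\gamma_y(r)\in Gy$ unless $r=y(t')$ for a root $t'$. In that case $\gamma_y(r)$ is a non-zero multiple of $\sigma_{t'}$, which lies in the plane only if $x=t'$. ∎

The value $\chi(a)$ is continuous in $(P,\Lambda,a)$, since it equals $\mathbf e\big(\int\langle\Lambda\,da/a\rangle\big)$ along a path from $1$ to $a$. By dominated convergence, for continuous $\phi$ the value $K_x\phi(y)$ is continuous in $(P,\Lambda,x,y)$ for $x\notin D$ and $y\in A^\circ$.

### 2.3. The Hecke integral at a pole

Fix a root $t$ with $\Lambda(t)\ne0$. Put $\sigma=\sigma_t$ and $A'=\mathbb C[z]/(\sigma)$. We consider the following analogue of Atkin's operator $U_p$:
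$$U\phi(y)=\int_{\mathbb C}\phi\Big(\frac{z-t}{r-y}\Big)\frac{\chi(r-y)^{-2}}{|\mathrm{Nm}(r-y)|^2}\,d^2r,\qquad y\in A^\circ.\tag{2.4}$$
By Lemma 2.2, only the point $r=y(t)$ needs attention.

If $t$ is multiple, we take $\phi$ smooth and vanishing near $[\sigma]\in\mathbb P(A/\mathcal P_1)$. The argument of $\phi$ is proportional to $(z-t)\gamma_y(r)$, with $\gamma_y$ now formed in $A'$. At $r=y(t)$ this is a non-zero multiple of $\sigma$. So the integrand vanishes near $r=y(t)$, and this remains true for nearby $y$, $P$ and $t$.

If $t$ is simple, we take any smooth $\phi$. Near $v=r-y(t)=0$ the integrand is a smooth function times
$$\kappa(v)=v^{-1-2\lambda_t}\,\bar v^{-1+2\bar\lambda_t}.$$
The integral over $|v|>\rho$ equals $c_0+c_1\rho^{-4i\operatorname{Im}\lambda_t}+o(1)$, with $c_1=0$ unless $\operatorname{Re}\lambda_t=0$. We define (2.4) as the finite part $c_0$. It does not depend on the local coordinate, so $U\phi$ is $G$-invariant in both cases.

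**Proposition 2.3.** *The operator $\frac{2|\Lambda(t)|}{\pi}U$ extends to a unitary isomorphism $\mathcal H^1\to\mathcal H^0$.*

*Proof.* Let $y$ run through a measurable subset of $A^\circ$ whose image in $A'$ meets almost every $G$-orbit once. Up to null sets, the points $y+s\sigma$ parametrise $G\backslash A$, and the points $1/(r-y)$ parametrise $\mathbb P(A'/\mathbb C)\cong\mathbb P(A/\mathcal P_1)$.

Put $w=1/(r-y(t))$ and write the density in (2.4) as $F_y(w)\,d^2w$. We have $\mathrm{Nm}(a)=a(t)\,\mathrm{Nm}_{A'}(a)$. So (2.1) for $A'$ gives the first of the identities
$$\|\phi\|^2=\int_{G\backslash A'}\int|F_y(w)|^2d^2w,\qquad \|\psi\|^2=\int_{G\backslash A'}\int|\psi(y+s\sigma)|^2d^2s,$$
and the second is Fubini's theorem. Put $p=P'(t)$. Since $r-y-s\sigma=(r-y)(1-sw\sigma)$ and $(z-t)\sigma=0$,
$$U\phi(y+s\sigma)=\int F_y(w)\,\frac{\chi(1-sw\sigma)^{-2}}{|1-psw|^{2}}\,d^2w .$$

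If $p=0$, the kernel is $\mathbf e(2\Lambda(t)sw)$. This is a Fourier transform, equal to $\pi/(2|\Lambda(t)|)$ times a unitary operator.

If $p\neq0$, the kernel is $\kappa(1-psw)$. After the substitution $v=1/(pw)$, the operator is $|p|^{-1}$ times a unitary operator followed by convolution with $\kappa$. For $\alpha-\alpha'\in\mathbb Z$, the Fourier transform of $v^{\alpha-1}\bar v^{\alpha'-1}$ with kernel $\mathbf e(v\xi)$ is
$$\pm\pi\frac{\Gamma(\alpha)}{\Gamma(1-\alpha')}\,\xi^{-\alpha}\bar\xi^{-\alpha'}$$
[GS, Appendix B]. So the multiplier of $\kappa$ has constant modulus $\pi/(2|\lambda_t|)$. As $p\lambda_t=\Lambda(t)$, we obtain the same constant. ∎

### 2.4. Separation of variables

The residue pairing makes $\mathcal P_N$ dual to $A/\mathcal P_1$, and $\mathcal P_{N+1}$ dual to $A/\mathbb C$. A hat denotes the Fourier transform with kernel $\mathbf e(-\langle fy\rangle)$.

An element of $\mathcal H^1$ is homogeneous of degree $-N-1+i\gamma$ on $\mathbb R^{2N+2}$, with $\gamma$ real. By Bochner's formula [SW, Ch. IV, Theorem 4.1], its Fourier transform is homogeneous of the conjugate degree. The spherical harmonics of degree $k$ are multiplied by a common constant times
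$$i^{-k}\,\Gamma\Big(\frac{k+N+1+i\gamma}2\Big)\Big/\,\Gamma\Big(\frac{k+N+1-i\gamma}2\Big),$$
which has modulus one. The map $u\mapsto f_u=\prod_i(z-u_i)$ has Jacobian $\pm\Delta(u)$. Therefore, for a suitable constant $C_d$,
$$\mathcal S\phi(u)=C_d\,\chi(f_u)^{-1}\hat\phi(f_u)$$
defines a unitary isomorphism $\mathcal S:\mathcal H^1\to\mathcal K$.

Suppose $(P_n,\Lambda_n)\to(P,\Lambda)$. For large $n$ the characters $\chi_n$ and $\chi$ agree on the unit circle, so restriction to the unit sphere identifies the corresponding spaces $\mathcal H^1$. The pairings, the Bochner multipliers and the values $\chi_n(f_u)$ converge. Hence $\mathcal S_n\to\mathcal S$ strongly, and by unitarity $\mathcal S_n^{-1}\to\mathcal S^{-1}$ strongly.

## 3. The Fuchsian case

In this section $P$ has simple roots $t_1,\dots,t_d$, and $t$ is a root with $\Lambda(t)\ne0$. Much of the next theorem is contained in [EFK3, EFK4, AT]. We give a full proof, because the confluence needs non-spherical characters and the exact relation with $U$.

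**Theorem 3.1.** *Theorems 0.1 and 0.2 hold when $P$ has simple roots. The bases can be chosen so that*
$$\mathcal S\phi_h=\Psi_h,\qquad U\phi_h=a_h\psi_h,\qquad |a_h|=\frac{\pi}{2|\Lambda(t)|}.$$

### 3.1. Boundedness and commutativity

**Lemma 3.2.** *Let $P_3$ be a monic cubic factor of $P$. For every unitary $\chi$, including $\chi=1$,*
$$\|K_x\|\le|P_3(x)|\,I(x),\qquad I(x)=\int_{\mathbb C}\frac{d^2r}{|P_3(r)(r-x)|}.$$
*Every $\psi\in\mathcal H^0$ is locally integrable on $A/\mathbb C$ and is a tempered distribution.*

*Proof.* Let $y_1,y_2,y_3$ be the values of $y$ at the roots of $P_3$, and let $\ell(y)$ be their second divided difference. Put
$$m(y)=\frac{|(y_1-y_2)(y_2-y_3)(y_3-y_1)|}{|\ell((z-x)y)|}.$$
Then $\int m|\psi|^2=I_0\|\psi\|^2$ and $\int|\theta|^2/m=I_1\|\phi\|^2$ over $\mathbb P(A/\mathbb C)$, where
$$I_0=\int m\Big(\frac1{r-y}\Big)d^2r,\qquad I_1=\int m\Big(\frac{y-s}{z-x}\Big)^{-1}d^2s.$$
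Here $I_0$ and $I_1$ are constants. Indeed, $I_0$ is invariant under $G$, and $I_1$ under scaling and translation by $\mathcal P_1$. Both groups have an open orbit on triples $(y_1,y_2,y_3)$.

Let $\Delta_3$ be the modulus of the Vandermonde determinant of the three roots. Taking $y=z$ gives $I_0=\Delta_3I(x)$. For $I_1$, take $y=(z-x)z$ and $s=P_3(x)/(r-x)$. At the three roots, $(y-s)/(z-x)$ then differs by a constant from $P_3(r)/((r-x)(r-z))$. This gives $I_1=|P_3(x)|^2I(x)/\Delta_3$. The bound follows from (2.2) and the Cauchy–Schwarz inequality.

The function $1/m$ is locally integrable, so $\psi$ is locally integrable away from the origin of $A/\mathbb C$. Finally, $|\psi|$ is homogeneous of degree $-d>2-2d$. ∎

Put $\tilde H_x=H_x/|P(x)|$. Choosing $P_3$ to vanish at the root nearest to $x$, we obtain
$$\|\tilde H_x\|\le C(1+|x|)^{2-d}\log\big(2+\operatorname{dist}(x,D)^{-1}\big).\tag{3.1}$$
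By Section 2.2, $H_x$ is weakly continuous in $x$.

**Lemma 3.3.** *The operators $H_x$ commute.*

*Proof.* Lemma 3.2 for $\chi=1$ justifies the use of Fubini's theorem. The operators $K_x^*K_{x'}$ and $K_{x'}K_x^*$ are the integrals over $(r,s)$ of $\pi$ applied, respectively, to
$$k_{x',r}\,l_{x,s}=\begin{pmatrix}0&(z-x)(z-x')\\-1&s+r(z-x)\end{pmatrix},$$
$$\iota_r^{-1}l_{x,s}\,k_{x',r}=\begin{pmatrix}z-x+rs&r(x-x'-rs)\\ s&z-x'-rs\end{pmatrix}.$$
In the second case we have used $G$-invariance. Exchanging $x$ and $x'$ is undone by $s\mapsto s+r(x'-x)$ in the first matrix, and by $r\mapsto r+(x'-x)/s$ in the second. ∎

### 3.2. Eigenvectors

Extend $\mathcal S$ by zero on $\mathcal H^0$. For $\psi\in\mathcal H^0$, consider the distribution $W=\chi^{-1}\hat\psi$ on the set of polynomials in $\mathcal P_{N+1}$ with $N+1$ distinct roots outside $D$.

**Lemma 3.4.** *We have $(\mathcal S\tilde H_x\psi)(u)=C_d\,W((z-x)f_u)$. In particular this function is symmetric in $x,u_1,\dots,u_N$.*

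*Proof.* The Fourier transform of (2.3) is
$$\widehat{K_x^*\psi}(f)=|P(x)|\,\bar\omega(x)\,\hat\psi((z-x)f).$$
This is an identity of distributions in $(x,f)$ on the set $P(x)f(x)\neq0$, where $(x,f)\mapsto(z-x)f$ is a local diffeomorphism. To verify it, pair both sides with a test function and apply Fubini's theorem. The integrals converge absolutely by Lemma 3.2 applied to $|\psi|$ and $\chi=1$. ∎

Let $\mathcal H'$ be the orthogonal complement of the common kernel of the $H_x$.

**Lemma 3.5.** *The space $\mathcal H'$ has an orthonormal basis of joint eigenvectors.*

*Proof.* Put $\tilde H(u)=\tilde H_{u_1}\cdots\tilde H_{u_N}$. By Lemmas 3.3 and 3.4, for $v\in\mathcal H$ the function $(\mathcal S\tilde H(u')v)(u)$ is symmetric in all $2N$ variables.

For real $\eta\in C_c(\Omega)$, put $T_\eta=\int\eta(u')\tilde H(u')\,d^{2N}u'$. Define $e_\eta\in\mathcal H$ by $(v,e_\eta)=\int\eta\,\mathcal Sv$. The symmetry gives
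$$(\mathcal ST_\eta v)(u)=\big(v,\tilde H(u)e_\eta\big).$$
By (3.1), $\int\|\tilde H(u)e_\eta\|^2|\Delta(u)|^2d^{2N}u$ is finite, so $\mathcal ST_\eta$ is Hilbert–Schmidt. If $\Pi$ is the projection onto $\mathcal H^1$, it follows that
$$H_xT_\eta=H_x\Pi T_\eta+\Pi T_\eta H_x$$
is compact.

If $0\neq v\in\mathcal H'$, then $H_xv$ is a non-zero vector of $\mathcal H'$ for $x$ in a non-empty open set. Iterating, we see that $\tilde H(u)v\neq0$ on a set of positive measure, so $H_xT_\eta v\ne0$ for some $x$ and $\eta$. Thus the commuting compact self-adjoint operators $H_xT_\eta$ split $\mathcal H'$ into finite-dimensional joint eigenspaces. Each of these is preserved by all the $H_x$. ∎

The grading of $\mathcal H$ anticommutes with $H_x$. So there are orthonormal systems $\psi_k\in\mathcal H^0$ and $\phi_k\in\mathcal H^1$, and non-zero continuous real functions $\beta_k$, such that
$$K_x\phi=\sum_k\beta_k(x)\,(\phi,\phi_k)\,\psi_k.\tag{3.2}$$

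**Lemma 3.6.** *Each $\beta_k$ is a multiple of $\beta_{h_k}$ for some $h_k\in\mathcal R$, and $\mathcal S\phi_k$ is a multiple of $\Psi_{h_k}$.*

*Proof.* We drop the index $k$ and put $b=\beta/|P|$. The symmetry in $2N$ variables shows that $\mathcal S\phi$ is a non-zero multiple of $\Psi=\prod_{i=1}^Nb(u_i)$. By Lemma 3.4, up to a non-zero constant,
$$W(f)=|\mu|^{2-d}\prod_{i=0}^Nb(u_i)\qquad\text{for}\quad f=\mu\prod_{i=0}^N(z-u_i).$$

We now use the $G$-invariance of $\psi$. In the coordinates $y_j=y(t_j)$, with $\lambda_j=\lambda_{t_j}$, it gives the equation of distributions
$$\sum_j\big(y_j^2\partial_{y_j}+(1+2\lambda_j)y_j\big)\psi=0 .$$
The dual coordinates are $\xi_j=f(t_j)/P'(t_j)$, and $\mathcal P_{N+1}$ is the hyperplane $\tau:=\sum\xi_j=0$. Extend $W$ off the hyperplane by a linear projection, and put $\vartheta_j=\xi_j\partial_{\xi_j}$. The Fourier transform of the equation is
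$$\mathcal D\big(W\delta(\tau)\big)=0,\qquad \mathcal D=\sum_j\xi_j^{-1}(\vartheta_j^2-\lambda_j^2).$$
Since $\sum\vartheta_jW=\frac{2-d}2W$, the terms containing derivatives of $\delta$ cancel. So $\mathcal DW=0$ on the hyperplane.

Put $\Theta(z)=\sum_j\vartheta_j/(z-t_j)$, so that $\partial_{u_i}=\Theta(u_i)$. On the hyperplane, consider the rational function of $z$
$$\frac1{f(z)}\Big(P\Theta^2+(P\Theta)'-\frac{Q_0}P\Big)W .$$
Its residues at the $t_j$ add up to $\mathcal DW$, and its residue at $u_i$ is $L_{u_i}W/f'(u_i)$. Write $P=z^d+p_1z^{d-1}+\cdots$. Then $(P\Theta^2+(P\Theta)')W$ and $Q_0W/P$ both equal
$$-\tfrac14\big(d(d-2)z^{d-2}+(d-2)^2p_1z^{d-3}\big)W+O(z^{d-4}).$$
Hence there is no residue at infinity, and $\sum_iL_{u_i}W/f'(u_i)=0$. With $x=u_0$, this reads
$$(Lb)(x)\,\Psi(u)=b(x)\,\mathcal G(x)\Psi(u).$$

Pair this with a test function $\eta(u)$ of small support such that $\int\eta\Psi=1$. We obtain $Lb=hb$ outside $N$ small discs, with $h\in\mathcal P_{N-1}$. A second choice of $\eta$, with discs disjoint from the first ones, gives the same $h$. So the equation holds on $\mathbb C\setminus D$. By ellipticity $b$ is smooth, and by (3.1) $\beta\to0$ on $D$. ∎

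### 3.3. Completeness and normalisation

**Lemma 3.7.** *For smooth $\phi$ there is a function $V\phi$ on $A^\circ$ such that, locally uniformly as $x\to t$,*
$$\frac{K_x\phi}{|P(x)|\,\omega(x)}=U\phi+\omega(x)^{-2}V\phi+o(1).$$

*Proof.* Use a smooth cut-off in $v=r-y(t)$. By Lemma 2.2, the part of the integral away from $v=0$ converges to the corresponding part of (2.4).

Put $\xi=t-x$ and write $A=\mathbb C\times A'$. The first component of the argument of $\phi$ is $\xi/v$. So the remaining part is
$$\int F(v,\xi/v,\xi)\,\kappa(v)\,d^2v,$$
where $F(v,w,\xi)$ is obtained by replacing that component by $w$.

At $v=\xi=0$ the second component is not the restriction of an element of $\mathcal P_1$, because otherwise $y$ would lie in $Gz$ or be constant in $A'$. Also $(1,0)\notin\mathcal P_1$. Hence $F$ is smooth, and $F$ and its first derivatives are $O((1+|w|)^{2-d})$.

Split the integral at $|v|=\rho=|\xi|^{1/2}$ and substitute $w=\xi/v$ in the inner part. Up to $O(\rho)$ we obtain
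$$\int_{|v|>\rho}F(v,0,0)\,\kappa(v)\,d^2v+|\xi|^2\kappa(\xi)\int_{|w|>\rho}F(0,w,0)\,\overline{\kappa(w)}\,d^2w .$$
If $\operatorname{Re}\lambda_t\ne0$, both integrals tend to their finite parts. If $\lambda_t=i\nu$, the two summands contain in addition the terms $\pm2\pi F(0,0,0)\rho^{-4i\nu}/(4i\nu)$, which cancel. Finally, $|\xi|^2\kappa(\xi)\,\omega(x)^2$ has a limit as $x\to t$. ∎

*Proof of Theorem 3.1.* We first bound $b_k$ near $t$. Put $\rho=\varepsilon/(1+|h_k|)$, with $\varepsilon$ small and fixed. The $\beta_k$ are uniformly bounded near a fixed regular point. Interior estimates for (0.2) on a disc of radius $\rho$ around that point give $c(\beta_k)\le C\rho^{-2}$. On $|x-t|\le\rho$ we have $|Q|\ge|\Lambda(t)|^2/2$. Using Lemma 1.5 inside this disc and (3.1) outside it, we obtain
$$|b_k|\le C(1+|h_k|)$$
on a fixed punctured neighbourhood of $t$.

The $h_k$ are distinct, because the $\phi_k$ are orthogonal. Let $\phi\in\mathcal S^{-1}\mathcal T$. It is smooth, being the Fourier transform of a smooth homogeneous function. By (1.3), we may apply dominated convergence to (3.2). Lemma 1.1 then gives, in $\mathcal H^0$,
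$$\frac{K_x\phi}{|P(x)|\,\omega(x)}=\sum_k\big(a_k+\bar a_k\,\omega(x)^{-2}\big)(\phi,\phi_k)\,\psi_k+o(1).$$
The function $\omega(x)^{-2}$ has more than one limit value as $x\to t$. Comparing with Lemma 3.7 by means of Lemma 2.1, we find
$$U\phi=\sum_ka_k\,(\phi,\phi_k)\,\psi_k .$$

Such $\phi$ are dense, so $U^*\psi_k=\bar a_k\phi_k$. By Proposition 2.3, both systems are complete, $U\phi_k=a_k\psi_k$, and $|a_k|=\pi/(2|\Lambda(t)|)$. Lemma 1.1 now gives $c(\beta_k)=\pi^2$.

The $\Psi_{h_k}$ form a basis of $\mathcal K$, so by Lemma 1.4 the $h_k$ exhaust $\mathcal R$. Adjusting signs and phases gives the required bases. Compactness and norm-continuity follow from Proposition 1.6(2) and the discreteness of $\mathcal R$. ∎

## 4. Confluence procedure

### 4.1. Unfolding the poles

**Lemma 4.1.** *Every admissible pair is a limit of admissible pairs $(P_n,\Lambda_n)$ in which $P_n$ has simple roots.*

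*Proof.* Choose $P_n\to P$ with simple roots $t_j$, and let $\lambda_j^0$ be the residues of $\Lambda/P_n$. By contour integration, their sum over the cluster of roots near $t\in D$ tends to $\lambda_t$.

In each cluster, round the real parts of all but one of the $\lambda^0_j$ to $\frac12\mathbb Z$. Then adjust the remaining one so that the sum equals $\lambda_t$. The corrections $\delta_j$ are bounded, and their sum over each cluster tends to zero. Therefore
$$\Lambda_n=\Lambda+\sum_j\delta_j\frac{P_n}{z-t_j}\longrightarrow\Lambda,$$
and all residues of $\Lambda_n/P_n$ lie in $\frac12\mathbb Z+i\mathbb R$. ∎

### 4.2. Proof of Theorems 0.2 and 0.3

Let $(P_n,\Lambda_n)\to(P,\Lambda)$ be admissible pairs, and suppose that Theorem 0.2 holds for every $(P_n,\Lambda_n)$.

By Proposition 1.6(1), all limit points of the sets $\mathcal R_n$ lie in $\mathcal R$. Two sequences $h_n\ne\tilde h_n$ in $\mathcal R_n$ cannot have the same limit, because $\Psi_{h_n}\perp\Psi_{\tilde h_n}$. So for large $n$ there is at most one point of $\mathcal R_n$ near a given $h\in\mathcal R$.

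Pass to a subsequence along which, for each $h\in\mathcal R$, such a point exists either for all large $n$ or for no large $n$. Let $\mathcal R'$ be the set of $h$ of the first kind. For $\Phi\in\mathcal T$ and large $n$, Parseval's identity and (1.3) give
$$\sum_{h\in\mathcal R_n,\ |h|\le\rho}|(\Phi,\Psi_h)|^2\ge\|\Phi\|^2-\frac{C}{\rho^2},$$
with $C$ independent of $n$ and $\rho$. Let $n\to\infty$, using Proposition 1.6(1), and then let $\rho\to\infty$. We obtain
$$\sum_{h\in\mathcal R'}|(\Phi,\Psi_h)|^2\ge\|\Phi\|^2 .$$
Thus the $\Psi_h$ with $h\in\mathcal R'$ form a basis of $\mathcal K$, and $\mathcal R'=\mathcal R$ by Lemma 1.4.

This proves Theorem 0.2 for $(P,\Lambda)$. Every subsequence contains a subsequence of the kind we used, so it also proves Theorem 0.3 for the given sequence.

By Lemma 4.1 and Theorem 3.1, Theorem 0.2 therefore holds for every admissible pair. The argument now applies to every convergent sequence, which proves Theorem 0.3. ∎

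### 4.3. Proof of Theorem 0.1

By Theorem 3.1 we may assume that $P$ has a multiple root $t$. Take $(P_n,\Lambda_n)$ as in Lemma 4.1 and roots $t_n\to t$. Let $U_n$ and $U$ be the operators (2.4) at $t_n$ and $t$. We identify the spaces $\mathcal H^1$ as in Section 2.4. By Theorem 3.1,
$$K^{(n)}_x=U_n\,\mathcal S_n^{-1}B^{(n)}_x\,\mathcal S_n,\qquad B_x^{(n)}\Psi_h=\frac{\beta_h(x)}{a_h}\Psi_h\quad(h\in\mathcal R_n),\tag{4.1}$$
where $|a_h|=\pi/(2|\Lambda_n(t_n)|)$. We take the limit of each factor.

*The diagonal operators.* For each $h\in\mathcal R$ let $h_n\to h$ be given by Theorem 0.3, with signs chosen so that $\beta_{h_n}\to\beta_h$. After passing to a diagonal subsequence, each $a_{h_n}$ converges to a number $a_h$ of modulus $\pi/(2|\Lambda(t)|)$. Define
$$B_x\Psi_h=a_h^{-1}\beta_h(x)\Psi_h,\qquad h\in\mathcal R.$$
By Proposition 1.6(2), the eigenvalues of $B_x$ and of $B_x^{(n)}$ are small for large $|h|$, uniformly in $n$ and locally uniformly in $x$. The remaining finite rank parts converge by Theorem 0.3. Hence $B_x$ is compact and norm-continuous, and $B_x^{(n)}\to B_x$ in norm for $x\notin D$.

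*The operators $U_n$.* Let $\phi$ be smooth and vanish near $[\sigma_t]$. By Section 2.3, the integrands of $U_n\phi(y)$ vanish near $r=y(t)$ for large $n$. By Lemma 2.2 and dominated convergence, $U_n\phi\to U\phi$ in $L^2_{loc}(A^\circ)$.

Such $\phi$ are dense. By Proposition 2.3 and Lemma 2.1, the maps $U_n:\mathcal H^1\to L^2(\mathcal C)$ are uniformly bounded for each compact $\mathcal C\subset A^\circ$. It follows that $U_n\phi_n\to U\phi$ in $L^2_{loc}(A^\circ)$ whenever $\phi_n\to\phi$ in $\mathcal H^1$.

*Conclusion.* Apply (4.1) to a continuous $\phi$. By Section 2.2, the left-hand side converges in $L^2_{loc}(A^\circ)$ to the integral (0.1). By Section 2.4 and the two steps above, the right-hand side converges to $U\mathcal S^{-1}B_x\mathcal S\phi$. Therefore
$$K_x=U\,\mathcal S^{-1}B_x\,\mathcal S,$$
and this operator is compact and norm-continuous.

Put $\phi_h=\mathcal S^{-1}\Psi_h$ and $\psi_h=a_h^{-1}U\phi_h$. These are orthonormal bases by Theorem 0.2 and Proposition 2.3, and $K_x\phi_h=\beta_h(x)\psi_h$. The vectors $\psi_h\pm\phi_h$ are joint eigenvectors of the $H_x$, with pairwise distinct eigenvalues $\pm\beta_h$. ∎

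## 5. Examples

### 5.1. The confluent Heun equations

For $d=4$, the non-reduced divisors have types $(2,1,1)$, $(2,2)$, $(3,1)$ and $(4)$. Equation (0.2) is then the confluent, doubly confluent, biconfluent or triconfluent Heun equation, with accessory parameter $h\in\mathbb C$. None of these divisors has three simple points. In each case the functions $\beta_h/|P|$, $h\in\mathcal R$, form an orthogonal basis of $L^2(\mathbb C)$.

### 5.2. Polynomial potentials

Take $P=z^d$ and send the pole to infinity by $w=1/z$. Equation (0.2) becomes $\partial_w^2\beta=q(w)\beta$, where $q$ is a polynomial of degree $2N+2$. Its lowest $N$ coefficients are free. The others are fixed, subject only to
$$\operatorname{res}_\infty\sqrt q\,dw\in\tfrac12\mathbb Z+i\mathbb R.$$

The monodromy is trivial. By Proposition 1.3, the oper is real exactly when all the asymptotic values of the ratio of two independent solutions lie on one circle. By Theorem 0.2, such potentials form an infinite discrete set, and the corresponding products $\prod_i\beta(w_i)$ form an orthogonal basis of $\mathcal K$.

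For example, fix $s\in\mathbb C$ and $\lambda\in\frac12\mathbb Z+i\mathbb R$, and consider
$$q=(w^2+s)^2+2\lambda w+E.$$
There is an infinite discrete set of energies $E\in\mathbb C$ for which the equation has a non-zero bounded real-valued solution on the whole plane. These solutions form an orthogonal basis of $L^2(\mathbb C)$.
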